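# The Generalized Young's Inequality for Real Analytic Maps and Related Entropy Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to its boundary, the set of $L^p$ indices for which the Brascamp–Lieb inequality holds locally when the linear maps are replaced by arbitrary real analytic maps. We also obtain the corresponding entropy inequalities. There is no restriction on the number of maps, on the dimensions of their fibers, or on their singularities. The proof rests on a monotone localization of an arbitrary set to sets of bounded algebraic complexity. As an application we find, up to its boundary, the $L^p\to L^q$ range for convolution with a generic analytic submanifold of any dimension and codimension.

Mathematics Subject Classification: 26D15, 44A12, 42B20, 14P15

## 1. Introduction

The subject of this paper is the nonlinear form of the generalized Young's inequality of Brascamp and Lieb [BL], [L]. For $j=1,\dots,m$, let $\pi_j$ be a real analytic map from a neighborhood of $0\in\mathbb R^n$ into $\mathbb R^{n_j}$, with $1\le n_j\le n$. Given positive numbers $p_j$, put $c_j=1/p_j$ and $c=(c_1,\dots,c_m)$. We ask whether there are a neighborhood $U$ of $0$ and a constant $C$ such that
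$$\int_U\prod_{j=1}^m f_j(\pi_j(x))\,dx\le C\prod_{j=1}^m\|f_j\|_{p_j}\tag{1.1}$$
for all nonnegative Borel functions $f_j$.

For linear maps the answer is known. After work of Barthe [Ba] and of Carlen, Lieb and Loss [CLL] on the global inequality with $n_j=1$, Bennett, Carbery, Christ and Tao [BCCT] proved that (1.1) holds exactly when
$$\sum_j c_j\operatorname{codim}\pi_j(V)\le\operatorname{codim}V\quad\text{for all subspaces }V.\tag{1.2}$$

For nonlinear maps, curvature and critical points change the answer. Carlen, Lieb and Loss showed that on the sphere $S^{N-1}$ the integral of $\prod f_j(v_j)$ is bounded by the product of the $L^p(S^{N-1})$ norms if and only if $p\ge2$. This is the origin of the factor $2$ in their entropy inequality, and the obstruction is a small cap around a critical point of one coordinate. They suggested that more general products be studied.

The case $m=2$ of (1.1) is already the problem of $L^p\to L^q$ bounds for averages over a family of submanifolds. Christ, Nagel, Stein and Wainger [CNSW] determined when there is some nontrivial bound. When the $\pi_j$ are submersions with *one dimensional* fibers, Tao and Wright [TW], building on Christ [Ch1], found all the indices up to the boundary, and Stovall [St] did so for $m>2$.

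For fibers of any dimension, the closest general results concern special scalings. Bennett, Bez, Buschenhenke, Cowling and Flock [BBBCF] prove (1.1) when the linearized inequality holds on all of $\mathbb R^n$. Gressman [G2] characterizes a class of multilinear Radon-like inequalities on a distinguished scaling line. For $m=1$, see [GHS]. Christ [Ch2] raised the question of how far almost extremal sets can be taken to have bounded algebraic complexity. We know of no earlier description of the indices for general maps.

We shall show that it is enough to test (1.1) on polynomial images of the cube $Q=[0,1]^n$.

**Definition.** A *trial family* is a polynomial map $\Phi:\mathbb R\times\mathbb R^n\to\mathbb R^n$, written $\Phi(\tau,u)$, with $\Phi(0,u)\equiv0$ and $\det\partial_u\Phi\not\equiv0$. Let $\tau^{a_0}$ be the highest power of $\tau$ dividing $\det\partial_u\Phi$. Let $\tau^{a_j}$ be the highest power dividing all $n_j\times n_j$ minors of $\partial_u(\pi_j\circ\Phi)$, with $a_j=\infty$ if they all vanish. Put
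$$\mathcal K=\Big\{c\in(0,\infty)^m:\ \sum_{j=1}^m c_ja_j(\Phi)\le a_0(\Phi)\ \text{ for every trial family }\Phi\Big\}.$$

**Theorem 1.** *For any real analytic maps $\pi_1,\dots,\pi_m$, the inequality (1.1) holds if $c$ is in the interior of $\mathcal K$, and fails if $c\notin\mathcal K$.*

For linear surjections, take $\Phi=\tau(u'+\tau^bu'')$, where $u=u'+u''$ with $u'\in V$ and $u''\in V^\perp$. Letting $b\to\infty$ gives (1.2). Near a pole of the sphere, with $N$ odd, the inequality of [CLL] is up to constants the case $n=N-1$, $\pi_1=|x|^{N-1}$, $\pi_{j+1}=x_j$. Here $\Phi=\tau u$ gives $p\ge2$.

The boundary of $\mathcal K$ cannot be included in general: for $m=1$ and $\pi_1(x)=x^2$, (1.1) holds exactly when $p_1>2$. We do not decide which boundary points are allowed, so Theorem 1 does not contain the endpoint results of [CLL], [BBBCF] or [G2]. Nor do we treat maps that are merely smooth, or decide whether $\mathcal K$ is always a polytope.

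As in [CLL], there is an entropy inequality. For a probability density $F$, let $S(F)=\int F\ln F\,dx$. Let $f_j$ be the law of $\pi_j$ under $F$, with $S(f_j)=\infty$ if this law has no density.

**Theorem 2.** *If $c$ is in the interior of $\mathcal K$, there are a neighborhood $U$ of $0$ and a constant $C$ such that*
$$\sum_{j=1}^m c_jS(f_j)\le S(F)+C\tag{1.3}$$
*for every probability density $F$ on $U$. If $c\notin\mathcal K$, there are no such $U$ and $C$.*

**Proof of Theorem 2:** We use the duality of [CLL] and [CC]. Take $U$ bounded. By (1.1), each $f_j$ is a density, and $G=\prod_j\min(f_j\circ\pi_j,M)^{c_j}$ satisfies $\int_UG\le C$. Jensen's inequality gives $\int F\ln G\le S(F)+\ln C$. Letting $M\to\infty$ gives (1.3).

Conversely, take $F=1_E/|E|$. Since $S(f_j)\ge-\ln|\pi_jE|$, (1.3) implies
$$|E|\le C\prod_j|\pi_jE|^{c_j}\quad\text{for compact }E\subset U.\tag{1.4}$$
The Appendix shows that (1.4) forces $c\in\mathcal K$. ∎

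The set $\mathcal K$ can often be computed by taking commutators. We do this for the convolution
$$Tf(x)=\int_Vf(x-\gamma(y))\,dy,$$
where $V$ is a small neighborhood of $0\in\mathbb R^k$, and $\gamma$ maps into $\mathbb R^N$ with $1\le k<N$.

Write $N=N_1+\dots+N_d$, where $N_r$ is the number of monomials of degree $r$ in $k$ variables for $r<d$, and $N_d$ is between $1$ and the number of monomials of degree $d$. Put $\Delta=\sum rN_r$. Suppose that the vectors $\partial^\nu\gamma(0)$ with $1\le|\nu|<d$ are independent. Modulo their span, the derivatives of order $d$ define a linear map $\sigma:\mathrm{Sym}^d\mathbb R^k\to\mathbb R^{N_d}$. We call $\gamma$ *well curved* at $0$ if, in addition, some nonconstant homogeneous $SL_k$-invariant polynomial in the $N_d\times N_d$ minors does not vanish at $\sigma$.

This is Gressman's condition of nonvanishing affine curvature [G1]. He showed that it can be met for all $k$ and $N$, so it holds for generic jets. It means nonzero torsion for curves, and nonzero Gauss curvature for hypersurfaces.

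**Theorem 3.** *Let $\gamma$ be real analytic and well curved at $0$, and let $V$ be small. Then $T:L^p(\mathbb R^N)\to L^q(\mathbb R^N)$ is bounded whenever $(1/p,1/q)$ is in the interior of the convex hull of*
$$(0,0),\qquad\Big(\frac N\Delta,\frac{N-k}\Delta\Big),\qquad\Big(1-\frac{N-k}\Delta,\,1-\frac N\Delta\Big),\qquad(1,1).$$
*For no smooth immersion $\gamma$ is $T$ bounded outside this convex hull.*

This was known for hypersurfaces [Li], for curves [Ch1], [TW], and for classes of submanifolds with $d=2$ [R], [O]. We know of no earlier general result with $k\ge2$ and $d\ge3$.

The proofs in [CLL] use a heat flow to carry trial functions monotonically to optimizers. General maps have no compatible heat flow, and we use a different interpolation. For $t$ increasing from $0$ to $1$, we split the uniform measure on a set $E$ into pieces. Each piece lives on a semialgebraic set $A$, and gives mass at most about $(|B|/|A|)^t$ to every other such set $B$. Applied to preimages under $\pi_j$, this bound limits the overlap of the projected pieces. As a result, $|E|$ is roughly a geometric mean of the volumes $|A|$, while $|\pi_jE|$ is roughly at least the same mean of the volumes $|\pi_jA|$.

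The comparison of a subvariety of greatest density with the fibers of a map goes back to Larsen and Pink [LP] and to Hrushovski and Wagner [HW]. The log-density method for graphs [BCCFV] is related. Our splitting uses the optimality condition of rate distortion theory [Bl]. Smooth parametrization of semialgebraic sets was used in Kakeya problems by Katz and Rogers [KR].

## 2. Definable sets and simple sets

"Definable" will mean definable in the o-minimal structure $\mathbb R_{\rm an,exp}$; see [DM]. This class contains the semialgebraic sets, and the graphs of $\exp$ and of analytic functions on compact cubes. It is closed under Boolean operations, products and projections. A *definable family* is the family of fibers of one definable set. We use the following published facts.

**(F1)** [DM] The number of connected components is bounded in a definable family. The boundary of a definable subset of $\mathbb R^n$ has dimension less than $n$. Definable injections preserve dimension.

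**(F2)** (Yomdin–Gromov parametrization, in the form of [PW, §5].) Given $r$ and a definable family of sets of dimension at most $k$ in a fixed cube, each nonempty member is the union of the images of a bounded number of $C^r$ maps on $(0,1)^k$. Their derivatives of orders $1,\dots,r$ are bounded by $1$, and they form a definable family.

**(F3)** [CLR] The volumes of the members of a globally subanalytic family of bounded sets are a polynomial in globally subanalytic functions of the parameters and their logarithms. In particular, they are definable.

**(F4)** (Cylindrical decomposition; see [CEGS].) Given $M$ polynomials of degree at most $b$, one can partition $\mathbb R^n$ into at most $C(n,b)M^{e(n)}$ connected semialgebraic sets, on each of which every polynomial has constant sign. Their complexity is bounded in terms of $n$ and $b$.

Here a set has *complexity at most $\kappa$* if it is a Boolean combination of at most $\kappa$ polynomial inequalities of degree at most $\kappa$. By (F1) and (F2), for $Y$ in a definable family of subsets of $Q$, the $\delta$-neighborhood of $\partial Y$ has volume at most $C\delta$ when $\delta\le1$.

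**Lemma 2.1.** *Given $n$ and $0<\eta<1$, there is $\kappa\ge2n$ with the following property. For every definable family of subsets of $Q$ there is $C$ such that, for each member $Y$ and each $0<\delta\le1$, $Y$ is covered by at most $C\delta^{-\eta}$ subsets of $Q$ of complexity at most $\kappa$, whose volumes add up to at most $|Y|+\delta$.*

**Proof:** Take $r\ge ne(n)/\eta$, and apply (F2) to $\partial Y$. Cut the parameter cubes into cubes of side $\rho$, and on each replace the map by its Taylor polynomial of degree $r-1$. Then $\partial Y$ is covered by at most $C\rho^{1-n}$ sets $N_i$, each the $C\rho^r$-neighborhood of a polynomial image of a cube. By the Tarski–Seidenberg theorem their complexity is bounded in terms of $n$ and $r$. Their union lies within $C\rho^r$ of $\partial Y$, so it has volume at most $C\rho^r$.

Apply (F4) to the polynomials defining $Q$ and the $N_i$. This gives at most $C\rho^{-r\eta}$ cells. A cell that meets $Y$ either lies in $Y$ or meets $\partial Y$, and in the second case it lies in some $N_i$. The cells meeting $Y$ therefore have total volume at most $|Y|+C\rho^r$. Choose $\rho^r$ comparable to a small multiple of $\delta$. ∎

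It matters that $\kappa$ does not depend on the family, and that $|Y|$ has coefficient one.

Let $Q^*=[-1,2]^n$. For a $C^1$ map $F:Q\to\mathbb R^k$, let $J(F)$ be the maximum over $Q$ of the absolute values of the $k\times k$ minors of $F'$. For maps $\pi_j$ analytic near $Q^*$, consider the condition
$$J(\Phi)\le C_0\prod_jJ(\pi_j\circ\Phi)^{c_j}\quad\text{for all polynomial }\Phi:Q\to Q^*\text{ of degree}<r.\tag{2.1}$$

**Lemma 2.2.** *Let $b=\min(1,c_1,\dots,c_m)$, and suppose that (2.1) holds with $rb\ge n+n/\eta$. Then for every definable family of subsets of $Q$ there is $C$ such that $|Y|^{1+\eta}\le C\prod_j|\pi_jY|^{c_j}$ for each member $Y$.*

**Proof:** Let $|Y|>0$. By (F2) there is a chart $\varphi:(0,1)^n\to Y$ with $\int|\det\varphi'|\ge|Y|/C$. Let $\rho$ be the reciprocal of an integer, with $\frac12\rho_0|Y|^{\eta/n}\le\rho\le\rho_0|Y|^{\eta/n}$, where $\rho_0$ is a small constant. For some subcube, $\psi(u)=\varphi(u_0+\rho u)$ satisfies $\int|\det\psi'|\ge\rho^n|Y|/C$.

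Let $\Phi$ be the Taylor polynomial of $\psi$ of degree $r-1$ at the center. It is within $C\rho^r$ of $\psi$ in $C^1$, so $\Phi(Q)\subset Q^*$.

Let $w$ be an $n_j\times n_j$ minor of $(\pi_j\circ\psi)'$, and fix the $n-n_j$ variables that are not differentiated in $w$. The resulting map has its values in $\pi_jY$. By (F1), each value has a bounded number of regular preimages. The area formula gives $\int|w|\le C|\pi_jY|$. Moreover, $w$ is within $C\rho^r$ of a polynomial of bounded degree, and all norms on such polynomials are equivalent. Hence
$$J(\pi_j\circ\Phi)\le C(|\pi_jY|+\rho^r).$$
Now (2.1) gives
$$\rho^n|Y|\le C\prod_j|\pi_jY|^{c_j}+C\rho^{rb},$$
with $C$ independent of $\rho_0$. Since $\rho^{rb}\le\rho_0\rho^n|Y|$, the last term can be absorbed. ∎

**Definition.** With $\eta$ fixed and $\kappa$ as in Lemma 2.1, a *simple set* is a subset of $Q$ of complexity at most $\kappa$.

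The simple sets form a definable family, which contains all subcubes of $Q$.

## 3. A monotone localization

We use the same letter for a density and for the measure it defines.

**Definition.** Let $0<t<1$. A bounded probability density $\mu$ is *$t$-balanced on* a simple set $A$ if it vanishes outside $A$ and
$$\mu(B)\le e^{1-t}\big(|B|/|A|\big)^t\quad\text{for all simple sets }B.$$

**Lemma 3.1.** *Let $0<t<1$, and let $\mu$ be a bounded probability density that vanishes outside a simple set $A$. Then $\mu$ is a countable convex combination $\sum\alpha_i\mu_i$, where $\mu_i$ is $t$-balanced on a simple set $A_i$, and*
$$\sum_i\alpha_i\big(S(\mu_i)+t\ln|A_i|\big)\le S(\mu)+t\ln|A|.\tag{3.1}$$

**Proof:** For a simple set $B$ of positive volume, let $\phi_B=|B|^{-t}1_B$. Consider the countably supported probability vectors $\rho=(\rho_B)$, with the complete $\ell^1$ metric. Put
$$g=\sum_B\rho_B\phi_B,\qquad H(\rho)=\int\ln g\,d\mu.$$
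Since $\int\phi_B\,d\mu\le\|\mu\|_\infty$, the map $\rho\mapsto g$ is bounded and continuous into $L^1(\mu)$. Thus $H$ is bounded above. By Fatou's lemma applied to $g-\ln g$, it is upper semicontinuous. At the point mass $\delta_A$ its value is $-t\ln|A|$.

Given $\zeta>0$, Ekeland's variational principle [E] provides $\rho$ such that
$$H(\rho)\ge-t\ln|A|,\qquad H(\rho')\le H(\rho)+\zeta\|\rho'-\rho\|_1\quad\text{for all }\rho'.$$
Let $m_B=\int(\phi_B/g)\,d\mu$, and take $\rho'=(1-h)\rho+h\delta_B$. Letting $h\downarrow0$ gives $m_B\le1+2\zeta$ for all $B$, by monotone convergence. If $\rho_B>0$, small negative $h$ is also allowed and $\phi_B/g\le1/\rho_B$, so $m_B\ge1-2\zeta$. Choose $\zeta<1/2$ with $(1+2\zeta)/(1-2\zeta)\le e^{1-t}$.

For $\rho_B>0$ put $\alpha_B=\rho_Bm_B$ and $\mu_B=\phi_B\mu/(m_Bg)$. These are bounded probability densities, and $\sum\alpha_B\mu_B=\mu$. For a simple set $B'$ of positive volume,
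$$\mu_B(B')\le\frac{m_{B'}}{m_B}\Big(\frac{|B'|}{|B|}\Big)^t,$$
so $\mu_B$ is $t$-balanced on $B$. The left side of (3.1) equals
$$\sum_B\alpha_B\int\ln\frac{\mu_B}{\phi_B}\,d\mu_B=S(\mu)-H(\rho)-\sum_B\rho_Bm_B\ln m_B.$$
The last sum is nonnegative by Jensen's inequality, since $\sum\rho_Bm_B=1$. ∎

Lemma 2.1 extends the balance condition to definable sets and functions. The loss in (3.3) below tends to zero as $t\to1$, and this will allow us to take infinitely many steps.

**Lemma 3.2.** *Let $\mu$ be $t$-balanced on $A$, and put $s=1-t$. For $Y$ of positive volume in a definable family of subsets of $Q$,*
$$\mu(Y)\le C|Y|^{t-\eta}|A|^{-t}.\tag{3.2}$$
*For $R$ in a definable family of functions on $Q$, if $0\le R\le M$, $M\ge1$ and $\int_AR\,dx\le|A|$, then*
$$\ln\int R^t\,d\mu\le s\Big(C\ln\frac es+2\eta\ln\frac M{|A|}\Big).\tag{3.3}$$
*The constants depend only on $\eta$ and the families.*

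**Proof:** If $R\le\sum_{l=1}^Lb_l1_{B_l}$ on $A$, with $b_l\ge0$ and $B_l$ simple, then by Hölder's inequality
$$\int R^t\,d\mu\le\sum_lb_l^t\mu(B_l)\le(eL)^s\Big(\sum_lb_l\frac{|B_l|}{|A|}\Big)^t.\tag{3.4}$$
Lemma 2.1 with $\delta=|Y|$ now gives (3.2).

For (3.3), put $r_i=se^{si}$, and let $I$ be the least index with $r_I\ge M$. Then $I\le Cs^{-2}M^\eta$ and $\sum_{i=1}^Ir_i\le6M/s$. Let $Y_i=\{x\in A:r_{i-1}<R\le r_i\}$, so that on $A$
$$R\le s1_A+\sum_{i=1}^Ir_i1_{Y_i}.$$
Cover each $Y_i$ by Lemma 2.1, with $\delta=s^2|A|/M$. We obtain (3.4) with
$$L\le CI\delta^{-\eta},\qquad\sum_lb_l|B_l|\le(s+e^s+6s)|A|\le e^{8s}|A|.$$
Taking logarithms gives (3.3). ∎

We now construct the localization. Fix $0<\theta<1/2$, suppose that $\eta\le\theta/6$, and put
$$s_k=(1-\theta)^k,\qquad t_k=1-s_k,\qquad w_k=t_k-t_{k-1}=\theta s_{k-1}.$$
Then $\sum_{k\ge1}w_k=1$, and $t_k\ge\theta$ for $k\ge1$.

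Let $E\subset Q$ be a nonempty finite union of dyadic cubes. From now on, constants $C$ may depend on $\theta$ and $\eta$, but not on $E$ or $k$. Start with $\mu_0=1_E/|E|$ and $A_0=Q$. Apply Lemma 3.1 with $t=t_1$, apply it to each resulting piece with $t=t_2$, and continue. This gives a countable tree.

Choose a point $X$ with density $\mu_0$. Descend the tree at random, passing from a node $\mu$ to its child $\mu_i$ with probability $\alpha_i\mu_i(X)/\mu(X)$. Let $(\mu_k,A_k)$ be the node reached at depth $k$. Given the path to that node, $X$ has density $\mu_k$. Define
$$\ell_k=-\ln|A_k|,\qquad\lambda_k=\mathbb E\ell_k,\qquad D_k=\mathbb E\big(S(\mu_k)-\ell_k\big),\qquad W=\sum_{k\ge1}w_k\lambda_k.$$
All these are nonnegative. The number $D_k$ is the mean relative entropy of $\mu_k$ with respect to the uniform density on $A_k$, and $D_0=-\ln|E|$.

**Lemma 3.3.** *We have $W\le D_0/(1-\theta)$ and $\limsup_kD_k\le\theta D_0+C$.*

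**Proof:** *Step 1 (Monotonicity).* By (3.1), $D_k+s_k\lambda_k\le D_{k-1}+s_k\lambda_{k-1}$. Summing, and using $s_k-s_{k+1}=(1-\theta)w_k$, we find
$$D_K+s_K\lambda_K+(1-\theta)\sum_{k=1}^{K-1}w_k\lambda_k\le D_0.\tag{3.5}$$
This proves the bound on $W$. The bound on $D_k$ will follow from (3.5) and
$$D_0\le W+C.\tag{3.6}$$

*Step 2 (Counting cubes).* Let $\delta$ be so small that $E$ is a union of dyadic cubes of side $\delta$, and put $\Lambda=n\ln(1/\delta)$. The cube $q$ of side $\delta$ containing $X$ has Shannon entropy $\Lambda-D_0$.

Let $\nu$ be the first $k\ge1$ for which $|A_k|<\delta^{1/4}$ or $k\ge\Lambda$. Reveal the path one node at a time, to depth $\nu-1$. At step $\nu$, reveal only that we have stopped, together with the cube $q$. For $k<\nu$ let $T_k$ be the union of the cubes of side $\delta$ that meet $A_k$, and let $T_\nu=q$.

After step $k+1$ the conditional law of $q$ is carried by $T_{k+1}$. Its relative entropy with respect to the preceding conditional law is therefore at least $-\ln\mu_k(T_{k+1})$. The chain rule for mutual information gives
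$$\Lambda-D_0\ge\mathbb E\sum_{k=0}^{\nu-1}-\ln\mu_k(T_{k+1}).$$

The term $k=0$ is nonnegative, and $t_0=0$. For $1\le k\le\nu-2$, the set $T_{k+1}$ is contained in the union of $A_{k+1}$ and the $\sqrt n\,\delta$-neighborhood of its boundary. By (3.2) and $|A_{k+1}|\ge\delta^{1/4}$,
$$\mu_k(T_{k+1})\le\big(|A_{k+1}|/|A_k|\big)^{t_k}\big(e^{s_k}+C\delta^{\theta/2}\big).$$
For the last term we use that $q$ is simple. Since $\sum s_k<\infty$ and $\nu\le\Lambda+1$, the errors have a bounded sum. Thus
$$\Lambda-D_0\ge\mathbb E\Big[\sum_{k=0}^{\nu-2}t_k(\ell_{k+1}-\ell_k)+t_{\nu-1}(\Lambda-\ell_{\nu-1})\Big]-C\ge\Lambda\,\mathbb Et_{\nu-1}-W-C.$$

*Step 3 (Passing to the limit).* We have shown that $D_0\le W+C+\Lambda\,\mathbb Es_{\nu-1}$. By the definition of $\nu$,
$$\Lambda s_{\nu-1}\le\Lambda(1-\theta)^{\Lambda-1}+4n\sum_{k\ge1}s_{k-1}\ell_k1_{\{\ell_k>\Lambda/(4n)\}}.$$
The tree does not depend on $\delta$, and $\mathbb E\sum s_{k-1}\ell_k=W/\theta$ is finite. By dominated convergence, $\Lambda\,\mathbb Es_{\nu-1}\to0$ as $\delta\to0$. This proves (3.6). ∎

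## 4. Proof of Young's inequality for analytic maps

The next theorem reduces the inequality for all sets to a finite dimensional condition.

**Theorem 4.1.** *Given $n$, $c\in(0,\infty)^m$ and $\varepsilon>0$, there is $r$ with the following property. If the $\pi_j$ are analytic near $Q^*$ and satisfy (2.1), then there is $C$ such that*
$$|E|^{1+\varepsilon}\le C\prod_j|\pi_jE|^{c_j}\quad\text{for all compact }E\subset Q.$$

We shall choose $\theta$ and then $\eta$, in terms of $c$ and $\varepsilon$ only. Take $r$ as in Lemma 2.2, and assume (2.1). Constants may now depend on the maps.

Taking $\Phi(u)=u$ in (2.1) shows that $\pi_j$ has rank $n_j$ almost everywhere. Hence, for a simple set $A$ of positive volume, the image of $1_A\,dx/|A|$ under $\pi_j$ has a density $g_{j,A}$. It vanishes outside a fixed bounded box $Z_j\supset\pi_jQ$. We choose the version given by the upper limit of averages over shrinking cubes, setting it to zero where that limit is infinite. By (F3), the functions $g_{j,A}$ form a definable family.

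Put $\beta=\frac12\theta\min_jc_j$.

**Lemma 4.2.** *If $\mu$ is $t$-balanced on $A$ and $t\ge\theta$, then*
$$\sum_jc_j\int\ln(1+g_{j,A}\circ\pi_j)\,d\mu\le\Big(1+\frac{6\eta}\theta\Big)\ln\frac1{|A|}+C,\tag{4.1}$$
$$\int(1+g_{j,A}\circ\pi_j)^\beta\,d\mu\le C/|A|.\tag{4.2}$$

**Proof:** For a vector $a$ of $m$ nonnegative integers, let
$$Y_a=\{x\in Q:\ 1+g_{j,A}(\pi_jx)\ge e^{a_j}\text{ for all }j\}.$$
These sets lie in one definable family, and $|\pi_jY_a|\le Ce^{-a_j}$ by Chebyshev's inequality. Lemma 2.2 gives $|Y_a|\le Ce^{-c\cdot a/(1+\eta)}$. By (3.2),
$$\mu(Y_a)\le C|A|^{-t}e^{-(t-2\eta)c\cdot a}.$$
Summing over $a$,
$$\int\prod_j(1+g_{j,A}\circ\pi_j)^{(t-3\eta)c_j}\,d\mu\le C|A|^{-t}\sum_ae^{-\eta c\cdot a}\le C|A|^{-t}.$$
Since $t-3\eta\ge t/2$, this implies (4.2), and by Jensen's inequality it implies (4.1). ∎

We return to the localization of a finite union $E$ of dyadic cubes.

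**Lemma 4.3.** *For each $j$,*
$$\ln\frac1{|\pi_jE|}\le\sum_{k\ge1}w_k\,\mathbb E\ln\big(1+g_{j,A_k}(\pi_jX)\big)+\theta D_0+\frac{2\eta}\theta\Big(1+\frac1\beta\Big)W+C.$$

**Proof:** We drop the index $j$. Let $f_k$ be the density of the image of $\mu_k$ under $\pi$, and put
$$g_k=g_{A_k}+s_k,\qquad h_k=\mathbb ES(f_k),\qquad m_k=\mathbb E\ln g_k(\pi X).$$
For $k\ge1$, $m_k$ is finite by (4.1). Relative entropy decreases under a map, and $g_k\ge g_{A_k}$. Therefore
$$h_k\le m_k+D_k.\tag{4.3}$$
The density $f_k$ is the average of the densities $f_{k+1}$ over the children of its node, so
$$h_{k+1}-h_k=\mathbb E\int f_{k+1}\ln(f_{k+1}/f_k)\ge0.$$
Also $h_0\ge-\ln|\pi E|$.

*Step 1 (A lower bound on each increment).* Fix $k\ge1$, a node at depth $k$, and one of its children. Put
$$M=\big(e^{\ell_{k+1}}/s_k\big)^{1/\beta},\qquad R=\frac{\min(g_{k+1},M)}{(1+s_k|Z|)\,g_k}\circ\pi.$$
These functions lie in a definable family that does not depend on $k$ or $E$, and $R\le M/s_k$. Moreover,
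$$\frac1{|A_k|}\int_{A_k}R\,dx\le\frac1{1+s_k|Z|}\int_Z\frac{g_{A_k}}{g_k}\,g_{k+1}\le1.$$
Since $R$ is a function of $\pi(x)$, Jensen's inequality gives
$$\int f_{k+1}\ln\frac{f_{k+1}}{f_k}\ge t_k\int\ln R\,d\mu_{k+1}-\ln\int R^{t_k}\,d\mu_k.$$
The last term is controlled by (3.3). By (4.2), the cost of the truncation at $M$ is
$$\int\ln^+\frac{g_{k+1}\circ\pi}M\,d\mu_{k+1}\le\frac1{\beta M^\beta}\int(g_{k+1}\circ\pi)^\beta\,d\mu_{k+1}\le Cs_k.$$
Taking expectations, we obtain
$$h_{k+1}-h_k\ge t_k(m_{k+1}-m_k)-Cs_k\ln\frac e{s_k}-2\eta s_k\Big(\lambda_k+\frac{\lambda_{k+1}}\beta\Big).\tag{4.4}$$

*Step 2 (Summation).* Add (4.4) for $1\le k<K$, sum by parts, and use (4.3) at $k=K$. Since $\sum s_k\ln(e/s_k)<\infty$ and $\sum s_{k-1}\lambda_k=W/\theta$,
$$h_0\le h_1\le\sum_{k=1}^{K-1}w_km_k+s_{K-1}m_K+D_K+\frac{2\eta}\theta\Big(1+\frac1\beta\Big)W+C.$$
By (4.1), $s_{K-1}m_K\le Cs_{K-1}(1+\lambda_K)$, which tends to zero. Let $K\to\infty$ and apply Lemma 3.3. ∎

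**Proof of Theorem 4.1:** Multiply the inequality of Lemma 4.3 by $c_j$, sum over $j$, and use (4.1). With $|c|=\sum c_j$,
$$\sum_jc_j\ln\frac1{|\pi_jE|}\le\Big[1+\frac{6\eta}\theta+\frac{2\eta|c|}\theta\Big(1+\frac1\beta\Big)\Big]W+|c|\theta D_0+C.$$
Recall that $W\le D_0/(1-\theta)$. Choosing first $\theta$ and then $\eta$ small makes the right side at most $(1+\varepsilon)D_0+C$. This proves the theorem for finite unions of dyadic cubes. A compact set is a decreasing intersection of closed sets of this kind, and their images decrease to its image. ∎

**Proof of Theorem 1:** Inequality (1.1) implies (1.4), so by the Appendix it fails outside $\mathcal K$.

Let $c$ be in the interior of $\mathcal K$. Choose $c''\in\mathcal K$, a rational vector $c'$ and $\varepsilon>0$ such that $(1+\varepsilon)c_j<c_j'<c_j''$ for all $j$. Let $r$ be given by Theorem 4.1 for $c'$ and $\varepsilon$. We claim that
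$$J(\Phi)\le\prod_jJ(\pi_j\circ\Phi)^{c_j'}\tag{4.5}$$
for all polynomial maps $\Phi$ of degree less than $r$ whose coefficients are small enough.

Because $c'$ is rational, the small coefficient vectors for which (4.5) fails form a subanalytic set. Suppose that $0$ is in its closure. The curve selection lemma [BM], [DM] gives an analytic arc $\Phi_\tau$ with $\Phi_0=0$ that lies in this set for small $\tau>0$.

Define $a_0,\dots,a_m$ for this arc as for a trial family. Then $J(\Phi_\tau)$ is comparable to $\tau^{a_0}$, and $J(\pi_j\circ\Phi_\tau)$ is comparable to $\tau^{a_j}$. Also $a_0<\infty$ and $a_j\ge1$. The failure of (4.5) gives $a_0\le\sum c_j'a_j$, and hence $a_0<\sum c_j''a_j$. This strict inequality persists when the Taylor series of the arc in $\tau$ is truncated at a high order. The truncation is a trial family, which contradicts $c''\in\mathcal K$. The claim is proved.

Let $U$ be a sufficiently small cube centered at $0$, and identify it with $Q$ by an affine map. Then (4.5) gives (2.1) for $c'$. Put $b_j=c_j'/(1+\varepsilon)$. By Theorem 4.1 and inner regularity, for Borel sets $F_j$,
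$$\Big|U\cap\bigcap_j\pi_j^{-1}F_j\Big|\le C\prod_j\min(1,|F_j|)^{b_j}.$$
If $\|f_j\|_{p_j}=1$, then $|\{f_j>y\}|\le y^{-p_j}$. Writing each $f_j$ as an integral of its level sets,
$$\int_U\prod_jf_j\circ\pi_j\,dx\le C\prod_j\int_0^\infty\min(1,y^{-p_j})^{b_j}\,dy.$$
This is finite because $p_jb_j>1$. ∎

The proof shows that, to locate $\mathcal K$ to a given accuracy, one needs only trial families whose degree in $u$ is bounded independently of the maps.

## 5. Determination of the indices by commutators

Fix a trial family $\Phi$. Let $\mathbb F$ be the field of quotients of analytic germs in $(\tau,u)$ at the origin, and let $\operatorname{ord}$ denote the order in $\tau$. Let $\mathcal O=\{f\in\mathbb F:\operatorname{ord}f\ge0\}$, a discrete valuation ring. The derivations $\partial/\partial u_i$ preserve $\mathcal O$. Hence
$$\mathcal L=\Big\{\sum_if_i\,\partial/\partial u_i:\ f_i\in\mathcal O\Big\}$$
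is closed under commutators.

We identify an analytic vector field $X$ near $0\in\mathbb R^n$ with its pullback $(\partial_u\Phi)^{-1}X\circ\Phi$. This identification respects commutators. If $X_1,\dots,X_n$ are independent at $0$, the determinant of their pullbacks has order $-a_0$. Consequently, if $n$ elements of $\mathcal L$ have coefficient matrix $M$ in such a frame, then
$$a_0\le\operatorname{ord}\det M.\tag{5.1}$$

**Lemma 5.1.** *Let $\pi_j$ be a submersion at $0$, and let $X_1,\dots,X_k$ be an analytic frame for the kernel of $d\pi_j$. For $\xi\in\mathbb F^k$ write $X(\xi)=\sum\xi_iX_i$. Then $\mathcal A=\{\xi:X(\xi)\in\mathcal L\}$ is a free $\mathcal O$-module of rank $k$, and the determinant of any basis of it has order $a_0-a_j$.*

**Proof:** Analytic changes of coordinates and of frame do not affect the orders. So assume that $X_i=\partial/\partial x_i$, and that $\pi_j$ is the projection on the last $n-k$ coordinates. The module $X(\mathcal A)$ is the intersection of $\mathcal L$ with a $k$-dimensional subspace. It is therefore free of rank $k$, and any basis of it extends to a basis of $\mathcal L$.

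In such a basis $\partial_u\Phi$ is block triangular. One diagonal block is the basis of $\mathcal A$; call the other $M'$. Then $\partial_u(\pi_j\circ\Phi)=(0\ \ M')$, so $a_j=\operatorname{ord}\det M'$. The orders of the two block determinants add up to $a_0$. ∎

**Example.** Suppose that each $\pi_j$ is a submersion whose fibers are the integral curves of a nonvanishing field $X_j$. By Lemma 5.1, $\tau^{a_0-a_j}X_j\in\mathcal L$. Suppose that $n$ iterated commutators of the $X_j$ are independent at $0$, and that $X_j$ occurs $d_j\ge1$ times in them altogether. Then (5.1) gives $a_0\le\sum d_j(a_0-a_j)$. Thus $\mathcal K$ contains the point $c_j=d_j/(d_1+\dots+d_m-1)$. These are the indices of Tao and Wright and of Stovall.

**Proof of Theorem 3:** On $\mathbb R^N\times\mathbb R^k$ take $\pi_1(x,y)=x$ and $\pi_2(x,y)=x-\gamma(y)$. Put
$$Y_i=\partial/\partial y_i,\qquad G_\nu=\partial^\nu\gamma\cdot\nabla_x,\qquad Z_i=Y_i+\partial_i\gamma\cdot\nabla_x.$$
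The $Y_i$ and the $Z_i$ are frames for the two kernels. Fix a trial family, and let $\mathcal A$ and $\mathcal B$ be the corresponding modules of Lemma 5.1. Write $a_0-a_1=k\alpha$ and $a_0-a_2=k\beta$. By the elementary divisor theorem, there are a basis $\xi_1,\dots,\xi_k$ of $\mathcal A$ and integers $b_l$ such that the vectors $\tau^{b_l}\xi_l$ are a basis of $\mathcal B$. Then $\sum b_l=k(\beta-\alpha)$.

*Step 1 (Commutators).* Extend $e^\nu\mapsto G_\nu$ to a linear map $G$ on symmetric tensors over $\mathbb F$. Let $\mathcal F_r$ be the $\mathbb F$-span of the $Y_i$ and of the $G_\nu$ with $1\le|\nu|\le r$. By the Leibniz rule, $[Y(\xi),\mathcal F_r]\subset\mathcal F_{r+1}$, and
$$[Y(\xi),Z(\zeta)]\equiv G(\xi\zeta)\pmod{\mathcal F_1},\qquad[Y(\xi),G(P)]\equiv G(\xi P)\pmod{\mathcal F_r}$$
for $P$ of degree $r$.

Let $\xi^\nu$ be a monomial of degree $r\ge2$ in $\xi_1,\dots,\xi_k$. Among the $l$ with $\nu_l>0$, choose one for which $b_l$ is least, so that $b_l\le\nu\cdot b/r$. Commute $Z(\tau^{b_l}\xi_l)$ successively with the fields $Y(\xi_i)$ of the remaining factors. This gives an element
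$$X_\nu\in\mathcal L,\qquad X_\nu\equiv\tau^{b_l}G(\xi^\nu)\pmod{\mathcal F_{r-1}}.$$

*Step 2 (Use of the curvature).* The fields $Y_i$, $Z_i$ and $G_\nu$ with $2\le|\nu|<d$, together with a suitable choice of $N_d$ fields $G_\nu$ of order $d$, form a frame near $0$. Let $\sigma_r$ be the matrix of $G:\mathrm{Sym}^r\mathbb F^k\to\mathcal F_r/\mathcal F_{r-1}$ in this frame.

For each $2\le r\le d$ there is a homogeneous invariant polynomial $P$, of some degree $e\ge1$ in the maximal minors, with $\operatorname{ord}P(\sigma_r)=0$. For $r<d$ it is the determinant, and for $r=d$ it is provided by the hypothesis. Invariance and homogeneity give
$$P(\sigma_r\circ\mathrm{Sym}^rg)=(\det g)^{erN_r/k}P(\sigma_r).$$
Adjoin $\tau^{1/r}$ to $\mathbb F$, and let $g$ have columns $\tau^{b_l/r}\xi_l$. Then $\operatorname{ord}\det g=k\alpha+k(\beta-\alpha)/r$. It follows that some maximal minor of $\sigma_r\circ\mathrm{Sym}^rg$ has order at most $N_r((r-1)\alpha+\beta)$.

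The columns of this matrix are $\tau^{\nu\cdot b/r}\sigma_r(\xi^\nu)$. By the choice of $l$ in Step 1, the corresponding $N_r$ elements $X_\nu$ have, modulo $\mathcal F_{r-1}$, a determinant of no greater order.

*Step 3 (Conclusion).* Apply (5.1) to the elements selected for $r=2,\dots,d$, together with the $Y(\xi_l)$ and the $Z(\tau^{b_l}\xi_l)$. Their coefficient matrix is block triangular, so
$$a_0\le k\alpha+k\beta+\sum_{r=2}^dN_r\big((r-1)\alpha+\beta\big)=(\Delta-N+k)\alpha+N\beta.$$
This is the inequality $(\Delta-N+k)a_1+Na_2\le\Delta a_0$. Hence $\big(1-\frac{N-k}\Delta,\frac N\Delta\big)\in\mathcal K$.

By Theorem 1, there are pairs $(1/p,1/q)$ arbitrarily close to $\big(\frac N\Delta,\frac{N-k}\Delta\big)$ for which
$$\int_B\int_{V'}h(x)f(x-\gamma(y))\,dy\,dx\le C\|h\|_{q'}\|f\|_p,$$
with $B$ a small cube and $V'$ a neighborhood of $0$. Being well curved is an open condition, so a finite covering lets us replace $V'$ by a fixed small $V$. Since $p<q$, Hölder's inequality lets us sum over a tiling of $\mathbb R^N$ by translates of $B$. Thus $T:L^p\to L^q$ is bounded.

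Duality gives bounds near the other middle vertex. Interpolation with the $L^1$ and $L^\infty$ bounds gives the whole interior. The last assertion of the theorem is proved in the Appendix. ∎

## Appendix

Here we give the trial sets that show that the ranges in Theorems 1, 2 and 3 cannot be enlarged.

Suppose that (1.4) holds, and let $\Phi$ be a trial family. For small $\tau>0$ the compact set $E_\tau=\Phi(\tau,Q)$ lies in $U$. By (F1) and the area formula,
$$|E_\tau|\ge C^{-1}\int_Q|\det\partial_u\Phi|\,du\ge C^{-1}\tau^{a_0}.$$

In each nonempty fiber of $\pi_j\circ\Phi(\tau,\cdot)$ on $Q$, select the lexicographically least point. The selected points form a definable family of sets of dimension at most $n_j$. Parametrize these sets by (F2). Then $\pi_jE_\tau$ is covered by a bounded number of images of $(0,1)^{n_j}$, under maps whose Jacobians are at most $C\tau^{a_j}$ by the Cauchy–Binet formula. Thus $|\pi_jE_\tau|\le C\tau^{a_j}$. Letting $\tau\to0$ in (1.4) gives $\sum c_ja_j\le a_0$, so $c\in\mathcal K$.

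The examples for Theorem 3 are standard; see [R], [G1]. Suppose that $T:L^p\to L^q$ is bounded. Translation invariance forces $p\le q$. If $f$ is the indicator of a ball of radius $\delta$, then $Tf\ge\delta^k/C$ on a set of volume at least $\delta^{N-k}/C$. This and duality give
$$\frac Np\le k+\frac{N-k}q,\qquad\frac{N-k}p\le\frac Nq.$$

Finally, the derivatives of $\gamma$ at $0$ of orders $1,\dots,r$ span at most $N_1+\dots+N_r$ dimensions. By Taylor's theorem, the points $\gamma(y)-\gamma(0)$ with $|y|\le\delta$ lie in a centered box that has $N_r$ sides of length $C\delta^r$ for each $r$. Let $f$ be the indicator of the doubled box. Then $\delta^{k+\Delta/q}\le C\delta^{\Delta/p}$, so $1/p-1/q\le k/\Delta$. These four inequalities describe the convex hull in Theorem 3.
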